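# Angle structures bound hyperbolic volume from below

Claude

*Autonomous unpublished manuscript*

**Abstract.** Futer and Guéritaud, extending work of Casson and Lackenby, proved that a 3-manifold with an angled decomposition is hyperbolic. For decompositions into angled polyhedra, we prove that the hyperbolic volume is at least the sum of the volumes of the pieces. In particular, Casson's volume conjecture for angled ideal triangulations is true.

## 1. Introduction

Let $M$ be a compact connected orientable 3-manifold with nonempty boundary. An *angled polyhedral decomposition* $\alpha$ divides the interior of $M$ into finitely many ideal polyhedra, glued face to face. Each polyhedron carries the dihedral angles of a convex ideal polyhedron in $\mathbb H^3$, and the angles around each edge sum to $2\pi$. When all pieces are tetrahedra, $\alpha$ is an *angle structure* on an ideal triangulation.

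The angles determine each piece up to isometry [Ri]. Let $V(\alpha)$ be the sum of the volumes of the pieces. The pieces need not fit together geometrically.

**Previous results.** Casson and Lackenby [La] showed that angled triangulations force hyperbolicity. Futer and Guéritaud [FG1, Theorem 1.1] proved this for angled blocks, which include angled polyhedra. These theorems give no information about the metric.

Casson's conjecture asserts that $V(\alpha)\le\operatorname{vol}(M)$ for every angle structure; see [FG2, §6.4] and [BW, Conjecture 1.18]. The best results I know are the following.

- Casson and Rivin proved it when the triangulation is geometric [FG2].
- Luo [Lu] extended this to geometric triangulations with flat tetrahedra.
- Ben Aribi and Wong [BW] related it, for FAMED triangulations, to the Andersen–Kashaev volume conjecture.

Ge's recent existence theorem for geometric triangulations does not give the inequality for arbitrary angled triangulations, as he notes [Ge, §6.1].

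**New results.** We prove the conjecture with no hypothesis on the triangulation, and extend it to polyhedra.

**Theorem 1.** *If $M$ has an angled polyhedral decomposition $\alpha$, then its interior is hyperbolic and*
$$\operatorname{vol}(M)\ \ge\ V(\alpha).$$
*Equality holds if and only if the pieces glue up to give the complete hyperbolic structure.*

By continuity, the inequality also holds on the closure of any nonempty polytope of angle structures. We do not treat blocks that cannot be compatibly cut into angled polyhedra, or the generalisation to Dehn fillings discussed in [FPS].

Let $v_3$ be the volume of the regular ideal tetrahedron, and let $|T|$ be the number of tetrahedra of $T$. A triangulation is *coloured* if its vertices have colours in $\{1,2,3,4\}$ and every tetrahedron has all four. The proof of Theorem 1 uses a second new result.

**Theorem 2.** *For every cusped hyperbolic 3-manifold and every $\varepsilon>0$, some finite cover $M'$ has a coloured ideal triangulation $T'$ with $v_3|T'|\le(1+\varepsilon)\operatorname{vol}(M')$.*

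Sections 2 and 3 use a skein algebra at roots of unity to prove $V(\alpha)\le v_3|T'|$ for suitable retriangulations $T'$. Section 4 proves Theorem 2, and Section 5 combines the two.

**Quoted results.** Tetrahedra in $M$ are understood to be truncated. An ideal triangulation is *essential* if no edge is properly homotopic into $\partial M$. We use the following facts about cusped hyperbolic $M$, together with the skein theory recalled in §3.1.

- **(Q1)** A triangulation with a nonnegative solution of the angle equations is essential [HRST, Theorem 6.1].
- **(Q2)** Suppose two essential triangulations of $M$ each admit a 2–3 move preserving essentiality. Then they are connected by 2–3 and 3–2 moves through essential triangulations [KSS].
- **(Q3)** $M$ is virtually fibred [Ag, Wi]. Abelian subgroups of $\pi_1M$ are separable [Ha].
- **(Q4)** If $M$ is fibred, then $\pi_1M$ has property MD: every measure-preserving action on a standard nonatomic probability space is a weak limit of actions factoring through finite quotients [Ke], [BT, Theorem 1.4].
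- **(Q5)** A critical point of $V$ on the polytope of angle structures gives the complete hyperbolic structure [FG2].

## 2. Estimates for the cyclic dilogarithm

Let $N$ run through large odd integers. Put $\kappa=N/2\pi$ and $q^z=e^{iz/\kappa}$. We write $X\lesssim Y$ if $X\le N^CY$ with $C$ independent of $N$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. Let
$$D(z)=\operatorname{Im}\mathrm{Li}_2(z)+\arg(1-z)\log|z|.$$
This is the signed volume of the ideal tetrahedron of shape $z$. Its maximum is $D(e^{i\pi/3})=v_3$.

A *Weyl system* consists, for each $N$, of unitary operators $Z_j,W_j$ ($1\le j\le n$) on a finite-dimensional Hilbert space and a vector $\Phi\ne0$. We require that operators with different indices commute, and that
$$Z_jW_j=qW_jZ_j,\qquad Z_j^N,\,W_j^N\in\{\pm1\},\qquad (x_jZ_j+y_jW_j)\Phi=\Phi .$$
Here $x_j=e^{a_j/N}$ and $y_j=e^{b_j/N}$. The numbers $a_j,b_j\in\mathbb C$ and the signs do not depend on $N$.

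Applying the *rotation*
$$(Z,W,x,y)\longmapsto(W^{-1},\,-W^{-1}Z,\,1/y,\,x/y)$$
at any index gives another Weyl system. Under $Z=\zeta$, $W=1-\zeta$, it corresponds to $\zeta\mapsto1/(1-\zeta)$, which preserves $D$ and the upper half-plane.

Each pair $Z_j,W_j$ generates a full matrix algebra. So the Hilbert space is $\mathcal H_1\otimes\dots\otimes\mathcal H_n\otimes\mathcal H_0$, where $\mathcal H_j$ consists of the functions on $\mathbb Z+\mu_j$, $\mu_j\in\{0,\frac12\}$, with $f(m+N)=\pm f(m)$, and
$$Z_jf(m)=q^mf(m),\qquad W_jf(m)=f(m-1).$$
Hence $\Phi=f_1\otimes\dots\otimes f_n\otimes f_0$, where
$$y_jf_j(m-1)=(1-x_jq^m)f_j(m).\tag{1}$$
Thus $f_j$ is a cyclic dilogarithm, as in [FK, BB].

If $f_j$ had one zero, it would vanish identically. So no factor $1-x_jq^m$ vanishes, and these factors have modulus at least a constant times $1/N$. Normalise $f_j(\mu_j)=1$. Comparing the sum of the logarithms in (1) with $D(e^{i\theta})=-\int_0^\theta\log|1-e^{it}|\,dt$ gives, uniformly in $m$,
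$$|f_j(m)|\approx e^{\kappa D(q^m)},\qquad \|f_j\|\approx e^{\kappa v_3}.\tag{2}$$

**Lemma 3.** *Let $n=3$. Fix $c\in\mathbb Z$ such that $q^c$ is an eigenvalue of $Z_1Z_2Z_3$, and let $\Pi$ be the projection onto its eigenspace. Then $\|\Pi\Phi\|\approx e^{-\kappa v_3}\|\Phi\|$.*

*Proof.* We have
$$\frac{\|\Pi\Phi\|^2}{\|\Phi\|^2}=\sum_{m_1+m_2+m_3\equiv c \bmod N}\ \prod_{j=1}^3\frac{|f_j(m_j)|^2}{\|f_j\|^2}.$$
If $\theta_1+\theta_2+\theta_3\in2\pi\mathbb Z$, then $\sum D(e^{i\theta_j})$ is twice the signed volume of an ideal tetrahedron, by Lobachevsky's formula. Its maximum is $2v_3$. By (2), the displayed ratio is $\approx e^{2\kappa(2v_3-3v_3)}$. ∎

The next proposition is where positive angles enter.

**Proposition 4.** *Let $U_e$ be finitely many fixed signed words in the $Z_j^{\pm1},W_j^{\pm1}$. Suppose their exponent vectors $(r_e,s_e)\in\mathbb Z^n\times\mathbb Z^n$ are linearly independent and satisfy $r_e\cdot s_{e'}=r_{e'}\cdot s_e$. Let $\operatorname{Im}\zeta_j>0$, and suppose each $U_e$ takes a positive real value at $Z_j=\zeta_j$, $W_j=1-\zeta_j$.*

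*Then there is a constant $L$ with the following property. For any fixed reals $t_e$ and all large $N$, there are reals $t'_e$ with $|t'_e-t_e|\le L$ such that the projection $\Pi$ onto the joint eigenspace $\{U_e=q^{t'_e}\}$ satisfies*
$$\|\Pi\Phi\|\gtrsim\exp\Big(\kappa\sum_j\big(D(\zeta_j)-v_3\big)\Big)\|\Phi\|.$$

*Proof.* Put $\theta_j=\arg\zeta_j$, $\beta_j=\arg(1-\zeta_j)$, $V=\sum D(\zeta_j)$ and $f=f_1\otimes\dots\otimes f_n$. We will pair finitely many Fourier coefficients of $f$ with integrals of size at most about $e^{-\kappa V}$, and show that the result has size $\approx1$.

*Step 1: reduction to Fourier coefficients.* Extend the span of the $(r_e,s_e)$ to a rational Lagrangian subspace. Every Lagrangian projects isomorphically onto one of the coordinate spaces obtained by choosing the $j$-th coordinate of either $r$ or $s$, for each $j$. Rotation acts on a coordinate pair by $(r,s)\mapsto(-r-s,r)$. After rotations we may therefore assume that
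$$r_e=-Qs_e\quad\text{for all }e,$$
with $Q$ a rational symmetric matrix. Fix an even integer $p>0$ such that $pQ$ has even integer entries.

Choose $w^0\in\mathbb R^n$ with $w^0\cdot s_e=t_e$. Let $w\in\mathbb Z^n$ be nearest to $\kappa(\beta-Q\theta)+w^0$, and put
$$\gamma(z)=q^{z\cdot Qz/2+w\cdot z}.$$
For $\nu\in\mathbb Z^n$, define a functional on $\bigotimes_{j\ge1}\mathcal H_j$ by
$$K_\nu(h)=\sum_{m\in(\mathbb Z^n+\mu)/pN\mathbb Z^n}h(m)\,\gamma(m)\,q^{\nu\cdot m/p}.$$
The summand is periodic by the choice of $p$, and $\|K_\nu\|\lesssim1$. Shifting $m$ gives
$$K_\nu\circ Z^{r_e}W^{s_e}=q^{(w+\nu/p)\cdot s_e-s_e\cdot Qs_e/2}\,K_\nu .$$
Now $U_e=\epsilon_eq^{c_e}Z^{r_e}W^{s_e}$ for a fixed sign $\epsilon_e$ and a fixed integer $c_e$. The hypothesis says that $\epsilon_e\exp i(r_e\cdot\theta+s_e\cdot\beta)=1$. Hence $K_\nu\circ U_e=q^{t'_e}K_\nu$, with $|t'_e-t_e|$ bounded in terms of $\nu,Q,p$ and the words.

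By (2), it suffices to find $L_0$, depending only on $Q$ and $p$, such that
$$\max_{|\nu|\le L_0}|K_\nu(f)|\gtrsim e^{\kappa V}.\tag{3}$$

*Step 2: a small reciprocal solution.* This is a version of the integrand of the Andersen–Kashaev state integral [AK]. On the strip $|\operatorname{Re}z-\kappa\theta_j|<5$, put
$$\Psi_j(z)=i\kappa\,\mathrm{Li}_2(x_jq^z)-b_jz/N,\qquad\text{so that}\qquad e^{\Psi_j'(z)}=(1-x_jq^z)/y_j.$$
Define
$$\log g_j(z)=\frac\pi2\int_{\mathbb R}\frac{\Psi_j(z+\frac12+it)}{\cosh^2\pi t}\,dt .$$
The residue theorem for $u\mapsto\Psi_j(z+u)/\sin^2\pi u$ gives $\log g_j(z)-\log g_j(z-1)=\Psi_j'(z)$. That is,
$$y_jg_j(z)=(1-x_jq^z)\,g_j(z-1).\tag{4}$$
The kernel has total mass one, and $\Psi_j'=O(1+|\operatorname{Im}z|/N)$. Therefore
$$\log|g_j(z)|=-\kappa\operatorname{Im}\mathrm{Li}_2(q^z)+O(1+|\operatorname{Im}z|/N).$$

Put $F(m)=f(m)\gamma(m)$ and $G(z)=\gamma(z)^{-1}\prod_jg_j(z_j)$. Let $m^0\in\mathbb Z^n+\mu$ be nearest to $\kappa\theta$. By (2),
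$$|F(m^0)G(m^0)|\approx1.\tag{5}$$

Write $\ell_j=-\operatorname{Im}z_j/\kappa$. When $|\operatorname{Re}z_j-m^0_j|\le1$ for all $j$, we have
$$\log|G(z)|=-\kappa\sum_j\psi_j(\ell_j)+O(1+|\ell|),\qquad \psi_j(\ell)=\operatorname{Im}\mathrm{Li}_2(e^{\ell+i\theta_j})+\beta_j\ell .$$
The derivative $\psi_j'(\ell)=\beta_j-\arg(1-e^{\ell+i\theta_j})$ increases from $\beta_j<0$ to $\beta_j+\pi-\theta_j>0$. It vanishes at $\ell=\log|\zeta_j|$. So $\psi_j$ has minimum $D(\zeta_j)$ and grows linearly at both ends.

Let $\mathcal C$ be the contour $\{\operatorname{Re}z_j=m_j^0+\frac12\text{ for all }j\}$. For every fixed $C$ we obtain
$$\int_{\mathcal C}e^{C|\ell|}\,|G(z)|\,|dz|\lesssim e^{-\kappa V}.\tag{6}$$
The same decay justifies the contour shifts below.

*Step 3: the pairing.* Put
$$\omega_j=q^{(m_j-z_j)/p},\qquad \xi_j=\frac{x_jq^{z_j}}{1-x_jq^{z_j}},\qquad I(R)=\sum_{m\bmod pN}\int_{\mathcal C}R\,F(m)G(z)\,dz .$$
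The $\xi_j$ are bounded on $\mathcal C$, uniformly in $N$.

Let $\tau_j$ subtract $1$ from both $m_j$ and $z_j$. It fixes every $\omega_i$, and it fixes $\xi_i$ for $i\neq j$. By (1) and (4),
$$\tau_j(FG)=\rho_jFG,\qquad \rho_j=\big(1+\xi_j(1-\omega_j^p)\big)\prod_i\omega_i^{-pQ_{ji}} .$$
Since $\rho_j=1$ at $\omega=(1,\dots,1)$, we can write
$$\rho_j-1=\sum_ih_{ji}(\omega_i-1),\qquad h_{ji}\in\mathbb Z[\xi_j,\omega_1^{\pm1},\dots,\omega_n^{\pm1}],$$
with polynomials $h_{ji}$ depending only on $Q$ and $p$. We claim that
$$I(\det h)=\pm(pN)^nF(m^0)G(m^0).\tag{7}$$

The matrix $a_{ji}=h_{ji}(\omega_i-1)$ has row sums $\rho_j-1$. By the matrix-forest theorem,
$$\det h=\frac1{\prod_i(\omega_i-1)}\sum_{\mathcal F}\ \prod_{j\text{ a root}}(\rho_j-1)\prod_{j\text{ not a root}}(-a_{j,\mathrm{parent}(j)}),$$
where $\mathcal F$ runs over the rooted forests on $\{1,\dots,n\}$.

Suppose $\mathcal F$ has an edge. Then some root $j$ has a child, and the child's factor cancels the pole at $\omega_j=1$. So the term of $\mathcal F$ is $(\rho_j-1)R$, where $R$ does not involve $\xi_j$ and has no pole at $\omega_j=1$. Its integrand is $(\tau_j-1)(RFG)$. The sum over $m$ is shift-invariant, and the $z_j$-contour can be moved by $-1$ without meeting a pole. This term therefore contributes zero.

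The forest without edges has integrand
$$\prod_j(\tau_j-1)\Big[\frac{FG}{\prod_i(\omega_i-1)}\Big].$$
Its contribution is the iterated residue in the strips $|\operatorname{Re}z_j-m_j^0|<\frac12$. This residue occurs only at $z=m^0$, for $m\equiv m^0 \bmod pN$. Each variable contributes a factor $\pm pN$, which proves (7).

Finally, expand $\det h=\sum_{|\nu|\le L_0}d_\nu(\xi)\,\omega^\nu$. Then
$$I(\det h)=\sum_{|\nu|\le L_0} K_\nu(f)\int_{\mathcal C}d_\nu(\xi)\,q^{-\nu\cdot z/p}\,G(z)\,dz .$$
The left side has modulus $\approx1$ by (5) and (7). Each integral is $\lesssim e^{-\kappa V}$ by (6). This proves (3). ∎

## 3. Angle structures obstruct simplification

Let $M$ be cusped hyperbolic and fibred. A *cutting set* $B$ is the union of one fibre $\Sigma$ and, in each boundary torus, one simple closed curve transverse to the fibration. A tetrahedron is *good* if it misses $B$. A 2–3 or 3–2 move is *good* if it involves only good tetrahedra.

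**Proposition 5.** *Let $T_0,\dots,T_r$ be essential triangulations of $M$, each obtained from the previous one by a good move. Suppose the tetrahedra of $T_0$ are embedded and $T_0$ has an angle structure $\alpha$. Then $V(\alpha)\le v_3|T_r|$.*

No angle structure is needed on $T_1,\dots,T_r$. The proof occupies the rest of this section.

### 3.1 The skein algebra

Cutting along $\Sigma$ gives $H=\Sigma\times I$. The components of $\partial M\setminus B$ may be taken to be vertical rectangles in $\partial\Sigma\times I$.

A *tangle* is a framed compact 1-manifold in $H$ with endpoints in the rectangles. The endpoints in each rectangle have distinct heights and upward framing. Let $\mathcal S$ be the $\mathbb Z[A^{\pm1}]$-module spanned by isotopy classes of tangles, modulo the Kauffman crossing and loop relations, and the relation that a trivial returning arc is zero. Retracting the rectangles to vertical segments identifies $\mathcal S$ with Muller's skein algebra of a marked surface [Mu, LP].

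A *unit* means $\pm A^j$. We use four known facts.

**(S1)** Exchanging the heights of two consecutive endpoints multiplies a tangle by $A^{\pm1}$, and a framing twist multiplies it by $-A^{\pm3}$. Moreover, suppose a ball meets $\partial H$ in discs within the rectangles. After isotoping these discs into separate height ranges, union with a fixed outside tangle is a linear map from the skein module of the ball to $\mathcal S$ [LP, §4].

**(S2)** The skein algebra of a marked surface is free. A basis is given by the crossingless diagrams without trivial components [Mu].

**(S3)** At $A=1$ the algebra is commutative. A flat $\mathrm{SL}_2\mathbb C$-bundle with a vector at each marking defines a character, which sends an arc to plus or minus the determinant of its two end vectors; see [KQ]. Using the hyperbolic holonomy and vectors representing the cusp points, we see that essential edges are nonzero in $\mathcal S_{A=1}$.

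**(S4)** Each specialisation $\mathcal S_A$ embeds in a quantum torus $\mathfrak X_A$. Let $A$ have odd order $N$. Raising generators to the $N$-th power defines a central embedding $\mathrm{Fr}:\mathfrak X_1\to\mathfrak X_A$. It sends an arc $e$ to its $N$-fold parallel $e^{(N)}$. This parallel is transparent, so that $e^{(N)}\cup t=\mathrm{Fr}(e)\,t$ for every tangle $t$ disjoint from it [LP, §§1.2–1.6].

Let $E_i$ be the set of edges of good tetrahedra of $T_i$. Thicken each such edge to a thin ribbon with vertical ends, in generic position, and keep that ribbon as long as the edge survives. For $k\in\mathbb N^{E_i}$, let $[k]$ be the tangle with $k_e$ parallel strands in the ribbon of $e$.

By (S3), we can fix a character $\chi$ of the Laurent polynomial ring $\mathfrak X_1$ with $\Lambda_e:=\chi(e)\ne0$ for all these edges. In particular $[k]\ne0$ in the free module $\mathcal S$.

The algebra $\mathfrak X_A$ is free over $\mathrm{Fr}(\mathfrak X_1)$, on the monomials with exponents in $[0,N)$. Apply $\chi$ to the coefficient of $1$. This gives a linear functional $\varphi$ on $\mathcal S_A$ with
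$$\varphi(\emptyset)=1,\qquad\varphi(e^{(N)}\cup t)=\Lambda_e\,\varphi(t).\tag{8}$$

### 3.2 Shape operators

The operators below are related to the quantum shape parameters of [GY, PP]. We derive the relations we need directly. Fix one of the triangulations, write $E$ for its set $E_i$, and let $A$ be an indeterminate.

In a good tetrahedron, label the pairs of opposite edges $P_1,P_2,P_3$ in the cyclic order given by the orientation. Regard them also as vectors in $\mathbb Z^E$. The Kauffman relation inside the tetrahedron reads
$$p_1+p_2+p_3=0,$$
where $p_i$ is a unit times two arcs parallel to $P_i$, and all three tangles have the same endpoints.

Take indices mod 3. For $k\ge P_{i+1}$, write $[k]=u\,(p_{i+1}\cup t)$, where $u$ is a unit and $t$ consists of strands near the edges. Replacing $p_{i+1}$ by $-p_{i+2}$ gives
$$u_i(k)\,[k+P_{i+2}-P_{i+1}]$$
for a unit $u_i(k)$. This unit does not depend on how $t$ is arranged near the edges, since a rearrangement multiplies both tangles by the same factor.

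We can compute $u_i(k)$ by moving the arcs onto the ribbons along isotopies independent of $k$. Passing an end of the ribbon of $e$ contributes $A^{\pm k_e}$. Hence $u_i(k)=\pm A^{l(k)}$, with a constant sign and an integral affine function $l$. Using this formula for all $k$, define operators on functions on $\mathbb Z^E$ by
$$(X_i\Phi)(k)=u_i(k)\,\Phi(k+P_{i+2}-P_{i+1}),\qquad Z=X_2,\qquad W=X_1^{-1}.$$
Since the exponents are affine, identities between monomials in these operators can be checked for large $k$.

**Lemma 6.**

1. *Operators from different tetrahedra commute. In one tetrahedron, $X_1X_2X_3=-1$.*
2. *$ZW=A^{4\epsilon}WZ$, where $\epsilon=\pm1$ is the same for all tetrahedra.*
3. *Suppose the tetrahedra around an edge $e$ are good and distinct, and there are $d\ge3$ of them. Let $U_e$ be the product of their operators $X_i$ with $e\in P_i$. Then $U_e$ is multiplication by $A^{4(\pm k_e+c_e)}$ for some $c_e\in\mathbb Z$.*

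*Proof.* (1) Replacements in disjoint balls commute. Three successive replacements give $p_2\mapsto-p_3\mapsto p_1\mapsto-p_2$.

(2) View the tetrahedron as a thickened square with upper diagonal $a$ and lower diagonal $b$. Normalise $p_3=ab$. Then $p_1,p_2$ are unit multiples of products of opposite sides. Exchanging heights at the corners gives
$$ap_1=A^{2\epsilon}p_1a,\qquad ap_2=A^{-2\epsilon}p_2a,\qquad p_1p_2=p_2p_1 .$$
Starting from $ap_3b$, the two orders of replacement give $A^{2\epsilon}p_1p_2$ and $A^{-2\epsilon}p_2p_1$. The sign $\epsilon$ is universal because the labellings respect orientation.

(3) Let $o,o'$ be the poles of the star of $e$, and let $w_1,\dots,w_d$ be its equatorial vertices. With suitable numbering, the $j$-th replacement changes $\{ow_j,o'w_{j+1}\}$ into $\{ow_{j+1},o'w_j\}$. The shifts cancel. So $U_e$ is multiplication by $\pm A^{l(k)}$ with $l$ affine.

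Suppose $k_e=0$ and the other coordinates are large. Shrink the star away from its outer faces to get an embedded ball $\Delta$. Pull into $\Delta$ a tangle $s$ consisting of two copies of each edge $ow_j$ and $o'w_j$. The $d$ replacements can be made within $\Delta$. They turn $s$ into $us$ for a unit $u$, and by (S1), $U_e$ multiplies by $u$ at all these $k$. Each replacement changes the skein class by a multiple of a tangle containing an arc from $o$ to $o'$.

View $\Delta$ as a thickened polygon in which $oo'$ is a side, and specialise to $A^4=1$. A crossing change now only changes a sign. Hence $(u-1)s$ lies in the ideal $J$ generated by the side $oo'$. This ideal is spanned by the basis diagrams containing that side.

On the other hand, $s$ is now a nonzero multiple of a product of straight chords $ow_i$ and $o'w_j$. Smoothing a crossing gives one term in $J$ and one such product with fewer crossings. So modulo $J$, the element $s$ is a nonzero multiple of a basis diagram not containing $oo'$. Thus $u=1$ whenever $A^4=1$. It follows that $u=A^{4c_e}$ with $c_e\in\mathbb Z$.

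Therefore $U_e=A^{4c_e+c'k_e}$ for some $c'$. Take another shape operator from one of the $d$ tetrahedra. It shifts $k_e$ by $\pm1$, and it commutes with $U_e$ up to $A^{\pm4}$, by (1) and (2). Hence $c'=\pm4$. ∎

### 3.3 Proof of Proposition 5

For odd $N$, choose $A$ with $A^N=1$ and $A^{4\epsilon}=q$. Fix logarithms of the $\Lambda_e$ and put $\lambda_e=\exp(N^{-1}\log\Lambda_e)$. By (8), the function
$$\Phi_i(k)=\lambda^{-k}\varphi([k]),\qquad k\in\mathbb N^{E_i},$$
is $N$-periodic. Since $\Phi_i(0)=1$, it is a nonzero vector in $\ell^2\big((\mathbb Z/N)^{E_i}\big)$.

The shape operators act unitarily on this space. Their $N$-th powers are fixed signs, because $N$ is odd and their exponents are affine. The relation $p_3=-p_1-p_2$ gives
$$\big(\lambda^{P_1-P_3}Z+\lambda^{P_2-P_3}W\big)\Phi_i=\Phi_i .$$
So the good tetrahedra of $T_i$, together with $\Phi_i$, form a Weyl system.

Call an edge of $T_0$ *inner* if all tetrahedra around it are good. We prove three estimates.

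**(a) The norm counts tetrahedra.** Suppose a 2–3 move creates the edge $e$. The old vector is the restriction of the new one to $k_e=0$. By Lemma 6(3), this restriction is the projection onto an eigenspace of $U_e$. After rotations, $U_e=Z_1Z_2Z_3$. By Lemma 3, the move multiplies the norm by $\approx e^{\kappa v_3}$. Therefore
$$\|\Phi_r\|\approx e^{\kappa v_3(|T_r|-|T_0|)}\|\Phi_0\|.\tag{9}$$

**(b) The angle structure forces a large coefficient.** For each good tetrahedron of $T_0$, choose $\zeta$ so that $\zeta$, $1/(1-\zeta)$ and $1-1/\zeta$ have as arguments the angles at $P_2$, $P_1$ and $P_3$. These three numbers are the values of $X_2$, $X_1$ and $X_3$ at $Z=\zeta$, $W=1-\zeta$.

The angles around an inner edge $e$ sum to $2\pi$, so the word $U_e$ takes a positive value. For generic $A$, Lemma 6(3) shows that these $U_e$ commute and that no nontrivial product of their powers is scalar. Their exponent vectors are therefore isotropic and independent.

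At our root of unity, write $U_e=q^{\pm k_e+c'_e}$. Apply Proposition 4 with $t_e=\pm L+c'_e$, using the same sign. The Hilbert space has dimension $\lesssim1$, and every tetrahedron has volume at most $v_3$. So there is $k\in[0,N)^{E_0}$, with $k_e\le2L$ for every inner edge, such that
$$|\Phi_0(k)|\gtrsim e^{\kappa(V(\alpha)-v_3|T_0|)}\|\Phi_0\|.\tag{10}$$

**(c) This coefficient is controlled by $T_r$.** We show that
$$|\Phi_0(k)|\lesssim\|\Phi_r\|.\tag{11}$$

Every non-inner edge of $E_0$ lies in a tetrahedron that is never moved, and it belongs to $E_r$. Thus $[k]=[l]\cup s$, where $l\in[0,N)^{E_r}$ and $s$ is the part along the inner edges. The tangle $s$ comes from a finite list independent of $N$. It lies within the union of the good tetrahedra, which the moves do not change.

Perturb $s$ to miss the edges of $T_r$ and to be transverse to its faces. By (8), we may add $N$ strands along every edge of $E_r$, at the cost of a fixed nonzero factor.

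Consider a point where $s$ crosses a face. Take one strand from an edge of that face. Slide it within the face up to this point, avoiding the other intersection points, and apply the Kauffman relation. In both smoothings, the two resulting arcs can be pushed off the face to opposite sides. This removes one intersection point.

After boundedly many such steps, each term consists of strands along the edges together with tangles inside individual tetrahedra. These tangles come from a fixed finite list. By (S2) for the square, each is a fixed linear combination of collections of arcs parallel to edges.

Hence $\varphi([k])$ is a sum of boundedly many values $\varphi([k'])$ with bounded coefficients, where $k'\in\mathbb N^{E_r}$ and $|k'|=O(N)$. The factors $\lambda^{\pm k}$ and $\lambda^{\pm k'}$ are bounded. This proves (11).

Combining (9), (10) and (11) gives $e^{\kappa V(\alpha)}\lesssim e^{\kappa v_3|T_r|}$. Letting $N\to\infty$ proves the proposition. ∎

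## 4. Efficient coloured triangulations

We now prove Theorem 2. The use of long Dehn fillings as efficient models comes from [FFM]. The use of property MD comes from [FLPS], which proves the analogous statement for integral cycles on closed manifolds.

Let $\widehat M$ be $M$ with each boundary torus collapsed to a point, called a cusp. In this section $M$ may be closed. Triangulations of $\widehat M$ are given by face pairings, and may have finite vertices as well as cusps. A colouring is *proper* if the ends of each edge have different colours.

**Lemma 7.** *Suppose $\widehat M$ is glued from polyhedral balls with at most $K$ cells each, and every cusp is a vertex. Colour the vertices arbitrarily with four colours. Suppose $a$ of the balls are properly coloured tetrahedra and $b$ are not. Then the colouring extends to a coloured triangulation with at most $a+C(K)\,b$ tetrahedra.*

*Proof.* We first show that a properly coloured triangulated $d$-sphere, $d\le2$, bounds a properly coloured ball, provided at least $d+2$ colours are available.

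For $d=0$, use one or two edges. For $d>0$, fix a colour $c$. For each vertex $v$ of colour $c$, fill its link inductively by a ball $B_v$ without that colour. Attach the cone $v*B_v$ along the star of $v$. The new sphere has no vertex of colour $c$, so we can cone it off to a new vertex of that colour.

Now treat the cells of $\widehat M$ in order of dimension. Leave properly coloured simplices alone. Fill every other cell by extending the triangulation of its boundary. For given $K$, only finitely many extension problems occur. ∎

**Lemma 8.** *If every colour occurs at a cusp, then a coloured triangulation of $\widehat M$ can be replaced by a coloured ideal triangulation with no more tetrahedra.*

*Proof.* This is dipole cancellation [FeG]. Let $v$ be a finite vertex of colour $c$. The dual graph is connected, and there is another vertex of colour $c$. So some face $t$ opposite $v$ is shared with a tetrahedron $\sigma$ whose vertex $v'$ of colour $c$ differs from $v$.

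Before any boundary identifications, the star of $v$ with $\sigma$ attached along $t$ is a ball. Retriangulate it as the cone from $v'$ over the disc $\operatorname{link}(v)\setminus\operatorname{int}t$. This preserves its boundary and the colouring, and removes $v$ and two tetrahedra. Repeat. ∎

**Lemma 9.** *For every $\varepsilon>0$, some closed hyperbolic 3-manifold $Y$ has a coloured triangulation $\mathcal T$ with $v_3|\mathcal T|\le(1+\varepsilon)\operatorname{vol}(Y)$.*

*Proof.* The reflection group of the regular ideal tetrahedron preserves a colouring of its tessellation. An orientation-preserving torsion-free subgroup of finite index gives a coloured cusped manifold with $n$ regular tetrahedra. A long Dehn filling $Y_0$ is closed and hyperbolic, has geodesic cores, and has volume arbitrarily close to $nv_3$.

Attach one meridian disc for each filling torus to the dual spine, in general position. By residual finiteness, for any $j$ there is a regular cover $Y\to Y_0$, of some degree $d$, in which each lifted core covers its image at least $j$ times. Lift the original spine, but add only one lifted meridian disc in each solid torus.

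The result is a special polyhedron whose complementary regions are balls. Give each ball the colour of its cusp. The dual triangulation has $dn$ properly coloured tetrahedra and $O(d/j)$ others. Apply Lemma 7 and take $j$ large. ∎

*Proof of Theorem 2.* Fix $Y$ and $\mathcal T$ from Lemma 9. We may realise a subdivision $\mathcal K$ of $\mathcal T$ by geodesic simplices. Indeed, by the Hauptvermutung, $\mathcal T$ has a common subdivision with a geodesic triangulation whose simplices are parametrised projectively.

Let $R\ge1$ exceed the diameters of the lifts to $\mathbb H^3$ of the tetrahedra of $\mathcal T$. In this proof, constants in $O(\cdot)$ depend only on $Y,\mathcal T,\mathcal K$.

Let $\delta>0$. By (Q3), we may assume that $M$ is orientable and fibred, with at least four cusps. Choose a neighbourhood $C$ of the cusps whose $100R$-neighbourhood is embedded and has volume at most $\delta\operatorname{vol}M$. After a further cover, the injectivity radius outside $C$ exceeds $100R$. These properties persist in covers.

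*Step 1: tiling most of a cover.* The compact space $\Omega=\mathrm{PSL}_2\mathbb C/\pi_1Y$ parametrises positions of the lifted pattern $\widetilde{\mathcal K}$ in $\mathbb H^3$. The group $\Gamma=\pi_1M$ acts on it, preserving Haar measure.

Let $K_0\subset\mathbb H^3$ be a compact set projecting onto $M\setminus\operatorname{int}C$, and let $K_1$ be its $20R$-neighbourhood. Let $S$ be the finite set of $g\in\Gamma$ with $gK_1\cap K_1\ne\emptyset$.

Let $\eta>0$. Apply (Q4) and average over the orbits of an approximating action. This gives a finite set $\mathcal O\subset\Omega$ with a transitive $\Gamma$-action $*$, in which all but $\eta|\mathcal O|$ points $\omega$ are *accurate*, meaning that
$$\operatorname{dist}(g*\omega,\,g\omega)<\eta\quad\text{for all }g\in S.$$

Let $M'=\Gamma\backslash(\mathbb H^3\times\mathcal O)$. This is a connected finite cover of $M$. Put $v=\operatorname{vol}M'$, and let $C'$ be the preimage of $C$. Place the pattern $\omega$ on $K_1\times\{\omega\}$. Let $X$ be the union of $C'$ and the images of the sets $K_1\times\{\omega\}$ with $\omega$ inaccurate. For small $\eta$, the $100R$-neighbourhood of $X$ has volume at most $2\delta v$.

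Outside $X$, overlapping patterns agree up to an error that tends to zero with $\eta$. Choose one point from each small cluster of corresponding vertices, and span geodesic simplices. A sufficiently small perturbation of the vertices of a cocompact geodesic triangulation is again a triangulation. So away from $X$ we obtain a triangulation locally isomorphic to $\widetilde{\mathcal K}$.

Group its simplices into copies of the tetrahedra of $\mathcal T$. Call the copies at distance at least $3R$ from $X$ *tiles*. They are consistently coloured, and they cover all points at distance at least $5R$ from $X$. For small $\eta$, each has at least $1-\varepsilon$ times the volume of its model.

Only $O(\delta v)$ tiles lack a neighbour. Since $\mathcal T$ is connected, the numbers of copies of any two of its tetrahedra differ by $O(\delta v)$. Comparing volumes, the number of tiles is at most
$$\frac{|\mathcal T|\,v}{(1-\varepsilon)\operatorname{vol}Y}+O(\delta v)\ \le\ \frac{1+\varepsilon}{1-\varepsilon}\cdot\frac{v}{v_3}+O(\delta v).\tag{12}$$

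*Step 2: the remainder.* Take a maximal 1-separated subset of $\partial C'$ and extend it to a maximal 1-separated subset of $M'\setminus\operatorname{int}C'$.

Any net point nearest to a point $x\in C'$ lies within a universal distance of the projection of $x$ to $\partial C'$. To see this, use the upper half-space model with $\partial C'$ at height 1 and $x=(0,t)$. There is a net point $(u_0,1)$ within distance 1 of $(0,1)$. If $(u,h)$ is a nearest net point, the distance formula gives $|u|\le|u_0|$ and $e^{-1}\le h\le1$.

Consequently the Voronoi cells of the net are convex polyhedra with $O(1)$ faces and at most one ideal vertex. Only $O(\delta v)$ of them are not covered by tiles. Each meets $O(1)$ of the geodesic simplices making up the tiles.

Cut each of these uncovered cells along the face planes of the simplices it meets, and keep the pieces outside the tiles. We get $O(\delta v)$ convex pieces. Each has $O(1)$ faces and, apart from contact at cusps, meets $O(1)$ other pieces and simplices. Subdivide the faces of the pieces and the adjacent tiles along their intersections.

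Now $\widehat{M'}$ is glued from polyhedral balls with $O(1)$ cells each. All but $O(\delta v)$ of them are unsubdivided, properly coloured tiles. Colour the cusps using all four colours, and colour the other new vertices arbitrarily. Lemmas 7 and 8 give a coloured ideal triangulation whose size satisfies the bound (12). Choosing first $\varepsilon$ and then $\delta$ small proves the theorem. ∎

## 5. Proof of Theorem 1

Hyperbolicity is [FG1, Theorem 1.1]. Both $V(\alpha)$ and $\operatorname{vol}(M)$ multiply by the degree of a finite cover, so we may pass to covers freely.

### 5.1 Triangulations

Let $\alpha$ be an angle structure on $T$. By (Q1), $T$ is essential. So its tetrahedra lift to embedded tetrahedra in the universal cover. By residual finiteness and (Q3), we may assume that they are embedded in $M$ and that $M$ is fibred. By Theorem 2, we may also assume that $M$ has a coloured ideal triangulation $T'$ with
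$$v_3|T'|\le(1+\varepsilon)\operatorname{vol}M .$$
The edges of $T'$ join distinct cusps, so $T'$ is essential.

Neither $T$ nor $T'$ has a tetrahedron glued to itself. Each therefore admits a 2–3 move preserving essentiality. Otherwise, adjacent tetrahedra in the universal cover would always have the same four ideal vertices, and that cover would have only four boundary components. By (Q2), there is a path of essential triangulations
$$T=T_0,T_1,\dots,T_r=T' .$$

These moves need not be good, so we pass to a cover in which almost all of their lifts are. Fix a cutting set in $M$ and an integer $j$. By (Q3), there is a regular cover $M_j$, of some degree $d$, with two properties:

- it factors through the $j$-fold cyclic cover dual to the fibre;
- its group meets each peripheral $\mathbb Z^2$ inside $j\mathbb Z^2$.

The preimage of the fibre then has at least $j$ components. In each boundary torus, so does the preimage of the chosen curve. Choose one fibre component, and one curve component in each torus. This gives a cutting set in $M_j$ that covers each part of the original one with degree at most $d/j$. It meets $b_0\le cd/j$ tetrahedra of the lift of $T$, with $c$ independent of $j$.

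Each move $T_i\to T_{i+1}$ lifts to $d$ moves with disjoint interiors. We perform these in rounds, keeping track of which tetrahedra in the lift of $T_i$ are *available*. Initially the good tetrahedra are available. In each round:

- perform exactly those lifted moves whose tetrahedra are all available;
- declare the outputs of performed moves available, and those of omitted moves unavailable;
- keep the status of all other tetrahedra.

Let $b_i$ count the unavailable tetrahedra in the lift of $T_i$. The next round omits at most $b_i$ moves, and $b_{i+1}\le3b_i$. So at most $3^rb_0$ moves are omitted in total.

We obtain a sequence of good moves ending at a triangulation with at most $d|T'|+3^rb_0$ tetrahedra. Every edge that occurs is a lift of an essential edge. Proposition 5 gives
$$d\,V(\alpha)\le v_3\big(d|T'|+3^rcd/j\big).$$
Divide by $d$ and let $j\to\infty$. Then $V(\alpha)\le v_3|T'|\le(1+\varepsilon)\operatorname{vol}M$. Since $\varepsilon$ was arbitrary,
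$$V(\alpha)\le\operatorname{vol}M .$$

If equality holds, then $\alpha$ maximises $V$ on the open polytope of angle structures. By (Q5), it gives the complete structure. The converse is immediate.

### 5.2 Polyhedra

We follow the covering argument of [LST]. Realise each piece as a convex ideal polyhedron.

Fix a vertex $u$ of one piece. Triangulate that piece by coning from $u$, and the other pieces by coning from arbitrary vertices. Where two triangulations of a face disagree, insert flat tetrahedra realising diagonal exchanges. The result has a nonnegative solution of the angle equations, and it contains an edge from $u$ to every other vertex of its piece. By (Q1), these edges are essential. Hence the vertices of any lifted polyhedron are distinct cusps of the universal cover.

By separability of peripheral subgroups, there is a finite cover in which the vertices of every polyhedron lie in distinct cusps. Order these cusps. Triangulate each face, and then each polyhedron, by coning from its least vertex. These subdivisions agree on faces and contain no flat tetrahedra. They give an angle structure whose volume is $V(\alpha)$ times the degree of the cover.

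The inequality now follows from §5.1. If equality holds, the tetrahedra give the complete structure on the cover, so the polyhedra give the complete structure on $M$. The converse is again immediate. ∎
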